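\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\BA}{\mathbb A}\newcommand{\BR}{\mathbb R}\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}
\newcommand{\RN}{\mathrm N}\newcommand{\NY}{\mathrm N(Y)}\newcommand{\nd}{\mathrm d}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\ve}{\varepsilon}
\newcommand{\CX}{\mathcal X}\newcommand{\CV}{\mathcal V}\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}
\newcommand{\sm}{\mathsf m}\newcommand{\sz}{\mathsf z}\newcommand{\sbb}{\mathsf b}\newcommand{\sW}{\mathsf W}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Improved Subconvexity over Number Fields]{Improved Subconvexity for Self-Dual $L$-Functions on $\GL_3$ over Number Fields}
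\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the first moment of self-dual $\GL_3\times\GL_2$ $L$-functions in short spectral windows over any number field. This lowers Qi's subconvexity exponent from $5/8$ to $5/9$, in both the $t$-aspect and the $\GL_2$ Archimedean aspect, and removes his condition on the relative sizes of the Archimedean parameters.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}{\small\tableofcontents}

\section{Introduction}

Let $\pi$ be a fixed self-dual cusp form on $\GL_3$. The values $L(\frac12,\pi\otimes f)$, for $f$ on $\PGL_2$, are non-negative \cite{Lap}, so a bound for their sum over a short family bounds each of them. Over $\BQ$, this idea leads to
\begin{equation}\label{theta}
L(\tfrac12+it,\pi)\ll(1+|t|)^{\vartheta+\ve},\qquad L(\tfrac12,\pi\otimes f)\ll(1+|t_f|)^{2\vartheta+\ve},
\end{equation}
with $\vartheta$ below the convexity exponent $\frac34$. Xiaoqing Li \cite{Li} obtained $\vartheta=\frac{11}{16}$. Using methods of Blomer \cite{Blo} and Young \cite{You}, Nunes \cite{Nun} reached $\frac58$, and Lin, Nunes, and Qi \cite{LNQ} reached $\frac35$; see \cite{GHLN} for a hybrid version. The argument of \cite{LNQ} ends with the second moment of $L(\frac12+it,\pi)$. After work of Aggarwal, Leung, and Munshi \cite{ALM} and of Pal \cite{Pal}, Dasgupta, Leung, and Young \cite{DLY} proved
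\begin{equation}\label{DLY}
\int_{-Q}^Q|L(\tfrac12+it,\pi)|^2\nd t\ll Q^{4/3+\ve}
\end{equation}
and deduced \eqref{theta} with $\vartheta=\frac47$.

Over a general number field, the best exponent that we know of is the $\frac58$ of Qi \cite{Qi2}. (Without self-duality, see \cite{Ber,Sch}.) Here we obtain $\frac59$ over every number field.

\subsection{Statement of Results}
Fix a number field $F$. For $v|\infty$ put $N_v=[F_v:\BR]$, and for $T=(T_v)_{v|\infty}$ put $\RN(T)=\prod T_v^{N_v}$. As in \cite{Qi2}, fix a self-dual cuspidal automorphic representation $\pi$ of $\PGL_3$ over $F$, spherical at every place. Let $\mathscr B$ be an orthonormal Hecke--Maass basis of the spherical cusp forms on $\PGL_2$ over $F$. At $v|\infty$ a form $f\in\mathscr B$ is induced from $|\ |_v^{i\nu_{f,v}}$; set $\mathrm C_\infty(f)=\RN(1+|\nu_f|)^2$. Define
\[
\mathcal M(T,M)=\sum_{f\in\mathscr B_{T,M}}L(\tfrac12,\pi\otimes f)+\int_{\BR_{T,M}}|L(\tfrac12+it,\pi)|^2\nd t,
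\]
where $f\in\mathscr B_{T,M}$, respectively $t\in\BR_{T,M}$, means that $|\nu_{f,v}|$, respectively $t$, lies in $[T_v-M_v,T_v+M_v]$ for all $v|\infty$.

\begin{thm}\label{main}
Suppose that $1\le M_v\le T_v$ for all $v|\infty$. Then
\begin{equation}\label{main1}
\mathcal M(T,M)\ll_{\ve,\pi,F}\RN(M)\RN(T)^{1+\ve}+\frac{\RN(T)^{9/8+\ve}}{\RN(M)^{1/8}},
\end{equation}
and
\begin{equation}\label{main2}
\mathcal M(T,M)\ll_{\ve,\pi,F}\RN(T)^{10/9+\ve}\prod_{v|\infty}\big(1+M_v/T_v^{1/9}\big).
\end{equation}
\end{thm}

\begin{rem}
Theorem 1.1 of \cite{Qi2} gives the bound $\RN(T)^{5/4+\ve}\prod M_v$, and assumes $T_v^\ve\le M_v\le T_v^{1-\ve}$ and $T_v\ge\RN(T)^\ve$. For totally real $F$, \eqref{main1} is Lindel\"of on average once $\RN(M)\ge\RN(T)^{1/9}$. The corresponding range in \cite{DLY}, for $F=\BQ$, is $M\ge T^{1/7}$.
\end{rem}

Let $\CX$ be the group of unitary Hecke characters of $F$ unramified at all finite places, with Haar measure $\nd\chi$. For $v|\infty$ define $t_{\chi,v}\in F_v$ by $\chi_v(e^z)=e(-\mathrm{Tr}_{F_v/\BR}(t_{\chi,v}z))$. Put $\mathrm C(\chi)=\RN(1+|t_\chi|)$.

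\begin{cor}\label{cor}
For all $f\in\mathscr B$ and $\chi\in\CX$,
\[
L(\tfrac12,\pi\otimes f)\ll_{\ve,\pi,F}\mathrm C_\infty(f)^{5/9+\ve},\qquad L(\tfrac12,\pi\otimes\chi)\ll_{\ve,\pi,F}\mathrm C(\chi)^{5/9+\ve}.
\]
In particular, $L(\frac12+it,\pi)\ll(1+|t|)^{5[F:\BQ]/9+\ve}$.
\end{cor}

Most of the work goes into the following mean value estimate, for which the large sieve gives only the exponent $\frac32$.

\begin{thm}\label{second}
Let $Q_v\ge1$, and let $\CX(Q)$ be the set of $\chi\in\CX$ with $|t_{\chi,v}|\le Q_v$ for all $v|\infty$. Then
\[
\int_{\CX(Q)}|L(\tfrac12,\pi\otimes\chi)|^2\nd\chi\ll_{\ve,\pi,F}\RN(Q)^{5/4+\ve}.
\]
\end{thm}

\subsection{Remarks on the Weyl Bound}
One expects the second term in \eqref{main1} to be unnecessary. That would give the Weyl exponent $\frac12$ in Corollary \ref{cor}, and we do not prove it. By \S\ref{setup}, an exponent $\beta$ in Theorem \ref{second} yields $\beta/(1+\beta)$ in Corollary \ref{cor}. The Weyl bound would thus follow from $\beta=1$, a cuspidal analogue of the conjectured sixth moment bound for $\zeta_F$.

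\subsection{Features of the Proof}
The passage from Theorem \ref{second} to Theorem \ref{main} follows the strategy of \cite{LNQ}. We use the reciprocity formula of Kwan \cite{Kwa}, extended to number fields by Wu \cite{Wu} and Yang \cite{Yan}. Our analysis of its weight function is modelled on \cite{You,Qi2}. At a complex place we enlarge the family by non-spherical forms. All phases are then holomorphic, and $\BR$ and $\BC$ can be treated together.

For Theorem \ref{second} we do not use the delta method behind \eqref{DLY}. We express the moment as the norm of a Fourier--Jacobi coefficient of a cusp form, and compare it with the $L^2$-norm of that form. Three ideas are borrowed. Venkatesh \cite{Ven} reduces the norm of a vector by a unipotent average. Bernstein and Reznikov \cite{BR} bound a restriction norm by thickening. Nelson and Venkatesh \cite{NV,Nel} work with vectors that are nearly invariant under a prescribed neighborhood of the identity.

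The particular neighborhood in \S\ref{vectors} thickens the nilmanifold to a tube of volume about $1$, and this is the source of the exponent $\frac54$. The tube overlaps itself heavily only near certain closed orbits. There we use Weil's bound, together with a Rankin--Selberg estimate showing that the cusp form has little mass near those orbits.

\subsection*{Notation}
Implied constants may depend on $F$, $\pi$, $\ve$, and a constant $A$ that can be taken arbitrarily large. The value of $\ve$ may change from line to line. We write $\doteq$ for equality up to a positive constant depending only on $F$ and $\pi$.

\part{Number Theoretic Preliminaries}

\section{Notation over Number Fields}
Let $\CO$, $\mathfrak D$, and $\BA$ be the ring of integers, the different, and the ad\`ele ring of $F$. The normalized module of $F_v$ is $|\ |_v$, so $|x|_v=|x|^{N_v}$ for $v|\infty$. The id\`ele norm is $|\ |_\BA$. Radii of balls in $F_v$ are measured with $|\ |_v$. Let $\psi$ be the standard character of $\BA/F$; thus $\psi_v(x)=e(-\mathrm{Tr}\,x)$ for $v|\infty$, and $\psi_v$ has conductor $\mathfrak D_v^{-1}$ for $v\nmid\infty$.

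\begin{lem}\label{count}
Let $\kappa\in\BA^\times$, $x\in\BA$, and $\mathcal A\subset x+\kappa F$. Suppose that $\mathcal A$ lies in a ball of radius $\ell_v$ at each $v|\infty$, and that $\prod_{v\nmid\infty}|\alpha-\alpha'|_v\le\ell$ for $\alpha,\alpha'\in\mathcal A$. Then
\[
\#\mathcal A\ll1+|\kappa|_\BA^{-1}\ell\prod_{v|\infty}\ell_v.
\]
If $\prod_{v\nmid\infty}\max(1,|\alpha|_v)\le d$ on $\mathcal A$, one may take $\ell=d^2$.
\end{lem}
\begin{proof}
Distinct elements satisfy $|\alpha-\alpha'|_\BA=|\kappa|_\BA$. Cover one of the balls by balls so small that each contains at most one element.
\end{proof}

\begin{lem}\label{sieve}
For $Q_v\ge1$ and complex numbers $c_{\mathfrak n}$,
\[
\int_{\CX(Q)}\Big|\sum_{\RN\mathfrak n\le N}c_{\mathfrak n}\chi(\mathfrak n)\Big|^2\nd\chi\ll(\RN(Q)+N)\sum|c_{\mathfrak n}|^2.
\]
\end{lem}
\begin{proof}
This is Gallagher's argument. A bump function of integral $1$ on the set $|x_v-1|\le c/Q_v$, with $c$ small, has Mellin transform $\gg1$ on $\CX(Q)$. By Plancherel on the id\`ele class group, the left side is $\ll\RN(Q)\sum|c_{\mathfrak n}c_{\gamma\mathfrak n}|$, summed over $\mathfrak n$ and $\gamma\in\mathfrak n^{-1}$ with $|\gamma_v-1|\ll1/Q_v$. Lemma \ref{count} allows $O(1+N/\RN(Q))$ such $\gamma$ for each $\mathfrak n$.
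\end{proof}

\section{Automorphic Forms on $\GL_3$}\label{GL3}
Let $G=\PGL_3$, and let $U_n$ be the upper unipotent group in $\GL_n$. Write $E_{ij}$ for the matrix units, $n_{ij}(x)=1+xE_{ij}$, and $U_{ij}=\{n_{ij}(x)\}$. Let $s_{ij}$ be the matrix of the transposition $(ij)$, and let $\sz(a)=\diag(a,a,1)$. Until \S\ref{counting}, $\GL_2$ is embedded in the upper left corner. Write $L(s,\pi)=\sum\lambda_\pi(\mathfrak n)\RN\mathfrak n^{-s}$. By \cite{JS}, $\sum_{\RN\mathfrak n\le N}|\lambda_\pi(\mathfrak n)|^2\ll N$.

\subsection{Archimedean Representations}
Let $v|\infty$, and realize the smooth vectors of $\pi_v$ in the $\psi_v$-Whittaker model. The norm $\|W\|^2=\int_{U_2\backslash\GL_2}|W|^2$ is invariant \cite{Bar}. Every smooth $\psi_v$-equivariant function on $\GL_2(F_v)$ with compact support modulo $U_2$ is the restriction of a unique $W$ \cite{Jac2,Kem}. This $W$ depends continuously on the function, by the closed graph theorem.

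The Langlands parameters of $\pi_v$ are $(\mu_v,0,-\mu_v)$ with $|\mathrm{Re}\,\mu_v|\le\frac7{32}$; see \cite{BB} and \cite[\S4]{Qi2}. In the induced model, a smooth matrix coefficient is majorized by the spherical function attached to the real parts of these parameters. Hence (see \cite[\S VII.8]{Kna})
\begin{equation}\label{mc}
\langle\pi_v(g)W,W\rangle\ll_W(\|g\|_v\|g^{-1}\|_v)^{-25/32+\ve},
\end{equation}
where $\|g\|_v=\max|g_{ij}|_v$, and the constant is controlled by a Sobolev norm of $W$.

\subsection{The Bessel Kernel}
Put $w(y)=\int W(\diag(y,1,1)n_{21}(x))\nd x$, and suppose that $w\in C_c^\infty(F_v^\times)$. The $\GL_3\times\GL_1$ local functional equation \cite{Jac1}, written as a Hankel transform \cite[\S17]{Qi1}, states that
\begin{equation}\label{lfe}
W(\sz(y)s_{13}s_{23})=|y|_v\int w(x)J(-xy)\nd^\times x.
\end{equation}
Here $J$ is the Bessel kernel of $\pi_v$. For $|x|\ll1$, it is $O(|x|_v^{-1/3})$ together with its derivatives in $\log x$. For large $x$,
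\begin{equation}\label{J}
J(x)=\sum_{\xi^3=x}\psi_v(-3\xi)|\xi|_v^{-1}B(\xi)+O(|x|^{-A}),
\end{equation}
where $B$ is a polynomial in $1/\xi$ and $1/\bar\xi$ (on each half-line if $v$ is real). This expansion may be differentiated. See \cite[Theorems 14.1, 16.6]{Qi1} and \cite[\S\S4, 11]{Qi2}.

\subsection{The Rankin--Selberg Integral}
For a bounded box $\mathcal B\subset F_\infty^3$, let $\Phi$ be the indicator function of $\mathcal B\times\widehat\CO^3$. For $s>1$ set
\[
E(g,s)=|\det g|_\BA^s\int_{F^\times\backslash\BA^\times}\sum_{\xi\in F^3\smallsetminus0}\Phi(t\xi g)|t|_\BA^{3s}\nd^\times t.
\]
Let $\varphi\in\pi$ be a pure tensor, with a fixed spherical vector at the finite places and Whittaker function $W$ at infinity. By \cite[\S4]{JS}, for $1<s\le2$,
\begin{equation}\label{RS}
\int_{G(F)\backslash G(\BA)}|\varphi|^2E(\cdot,s)\ll_sI(s):=\int_{U_3\backslash\GL_3(F_\infty)}|W(g)|^21_{\mathcal B}(e_3g)|\det g|_\infty^s\nd g.
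\end{equation}
The invariance of the norm gives $I(1)\doteq\mathrm{vol}(\mathcal B)\|W\|^2$.

\part{Analysis over Archimedean Fields}

In this part we fix $v|\infty$. We write $F,\psi,\pi,G$ for the local objects, but keep the notation $|\ |_v$. As above, a unitary character $\chi$ of $F^\times$ satisfies $\chi(e^z)=\psi(t_\chi z)$.

\section{Stationary Phase Lemma}
\begin{lem}\label{sp}
Let $\lambda\in F$, and let $V$ be smooth and supported in a fixed annulus. Let $f$ be $F$-analytic near the annulus, with $f'$ and $(xf')'$ nowhere zero. Put
\[
I=\int\psi(\lambda f(x))\chi(x)V(x)\nd^\times x.
\]

{\rm(1)} We have $I\ll(1+|\lambda|_v)^{-1/2}$. Unless $|t_\chi|\asymp|\lambda|$, we have $I\ll(1+|\lambda|+|t_\chi|)^{-A}$.

{\rm(2)} Suppose that $f(x)=x$, that $|t_\chi|\asymp|\lambda|\gg Y^4\ge1$, and that the $j$-th derivatives of $V$ are $O_j(Y^j)$. Then $I=\gamma\cdot(V(-t_\chi/\lambda)+O(Y^2/|\lambda|))$, where $\gamma$ is independent of $V$ and $|\gamma|\asymp|\lambda|_v^{-1/2}$.

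{\rm(3)} We have $\int\psi(\lambda(x+1/x))V(x)\nd x\ll(1+|\lambda|_v)^{-1/2}$.

\noindent In {\rm(1)} and {\rm(3)} the constants are controlled by finitely many derivatives of $V$. They are uniform for $f$ in a compact family.
\end{lem}
\begin{proof}
For $F$-analytic $g$, the real phase $\mathrm{Tr}\,g$ has gradient of size $|g'|$ and Hessian determinant of size $|g''|_v$. Apply \cite[Theorems 7.7.1, 7.7.5]{Hor} in the variable $\log x$.
\end{proof}

\section{Analysis of the Hankel Transform}\label{hankel}
Let $1\le M\le T$, and let $\mu$ be a unitary character with $|t_\mu|\asymp T$. Fix a bump function $k\ge0$ of integral $1$, supported very near $0$. Fix $k_0\in C_c^\infty(F^\times)$ with $\int k_0\,\nd^\times z=1$. Let $\sbb(y,q)=\left(\begin{smallmatrix}y&0\\q&1\end{smallmatrix}\right)$. These matrices give coordinates on $U_2\backslash\PGL_2$, in which the invariant measure is $\nd\sbb=|y|_v^{-1}\nd^\times y\,\nd q$.

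Define a $\psi$-equivariant function $\phi$ on $\PGL_2$, and $W^\circ,W\in\pi$, by
\begin{gather*}
\phi(\sbb(y,q))=|M|_v^{1/2}\mu(y)k(M(y-1))k(q),\\
W^\circ(\sz(z)\sbb)=k_0(z)\phi(\sbb),\qquad W=\int\overline{\phi(\sbb)}\,\pi(\sbb)W^\circ\nd\sbb.
\end{gather*}
Then $\|\phi\|\asymp1$, and
\begin{equation}\label{Wshape}
W(\sz(z)\sbb(y,q))=k_0(z)\mu(y)k_1(M(y-1),q),
\end{equation}
where $k_1$ has small support and bounded derivatives. For a generic irreducible unitary representation $\sigma$ of $\PGL_2$ and a unitary character $\chi$, put
\begin{align*}
h(\sigma)&=\sum_{W'}|\langle\phi,W'\rangle_{U_2\backslash\PGL_2}|^2,\\
\tilde h(\chi)&=\iint W(\sz(xu)n_{32}(u))\chi(x)|x|_v^{-1/2}\nd^\times x\,\nd^\times u.
\end{align*}
Here $W'$ runs over an orthonormal basis of the Whittaker model of $\sigma$, for the Kirillov norm. Clearly $h\ge0$.

\begin{lem}\label{hlower}
Let $T_0$ be a large constant. If $T\ge T_0$ and $\sigma$ is induced from a unitary $\mu'$ with $|t_{\mu'}|\asymp T$ and $|t_{\mu'}-t_\mu|\le M$, then $h(\sigma)\gg|MT|_v^{-1}$. If $T=M=1$, then $h\gg1$ on any given compact set of principal and complementary series, provided the support of $k$ is small enough.
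\end{lem}
\begin{proof}
Take the vector of the induced model whose restriction to the lower unipotent group is a fixed bump function $f_0$, equal to $1$ on the unit ball. Its Jacquet integral $W'$ has norm $\asymp1$ (see \cite[\S3.1]{MV}), and
\[
W'(\sbb(y,q))=\mu'(y)|y|_v^{1/2}\int\mu'(x)^{-2}\psi(-x)f_0(q+y/x)\nd^\times x.
\]
Apply Lemma \ref{sp} to dyadic ranges of $x$. On the support of $\phi$, the integral is $\gamma(1+O(1/T))$ for a constant $\gamma$ with $|\gamma|\asymp|T|_v^{-1/2}$. Also $\mu/\mu'$ is close to $1$ there. Hence $|\langle\phi,W'\rangle|\gg|MT|_v^{-1/2}$.

For the second assertion, choose locally continuous families of $W'$ with $W'(1)\ne0$, and use compactness.
\end{proof}

\begin{lem}\label{hdual}
We have $\tilde h(\chi)\ll|T|_v^{-1+\ve}(1+M|t_\chi|/T)^{-A}$.
\end{lem}
\begin{proof}
Apply \eqref{lfe} to the right translate of $W$ by $s_{12}n_{23}(1/u)\diag(-u,1,1)$. Then
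\[
w(p)=\int W\begin{pmatrix}0&p\\-u&z\end{pmatrix}\psi(z/u)\nd z=\int W\begin{pmatrix}up/z&0\\-u&z\end{pmatrix}\psi(p/z+z/u)\nd z,
\]
which lies in $C_c^\infty(F^\times)$. By the Bruhat decomposition in the lower right block, the left side of \eqref{lfe} is $\psi(yu)W(\sz(-yu^2)n_{32}(u))$. Evaluate at $-x/u$, substitute $p=yz^2/u$, and use \eqref{Wshape}. We obtain
\begin{gather*}
\tilde h(\chi)=\iiint\mu(y)\chi(x)I(x,y,u)\,\nd^\times y\,\nd^\times x\,\nd^\times u,\\
I=\psi(x)\frac{|x|_v^{1/2}}{|u|_v}\int k_0(z)k_1\Big(M(y-1),-\frac uz\Big)\psi\Big(\frac{(1+y)z}u\Big)J\Big(\frac{xyz^2}{u^2}\Big)\nd z.
\end{gather*}

Put $\rho=(y-1)/(y+1)$. On the support of $I$, both $u$ and $M\rho$ are small. If $|x|\ll|u|^2$, integrate by parts in $z$. Otherwise insert \eqref{J}, and parametrize $z$ and its cube root $\xi$ together by $z=uxy\tau^3$, $\xi=xy\tau^2$. The phase becomes
\[
x+xy\big((1+y)\tau^3-3\tau^2\big).
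\]
Its only non-zero critical point is $\tau=2/(1+y)$. This point is non-degenerate, has critical value $x\rho^2$, and is near the support only if $|xu|\asymp1$. Stationary phase now gives
\[
I=\psi(x\rho^2)I_1+I_2,\qquad I_1\ll1,\qquad I_2\ll|u|^A\min\big(|x|_v^{1/6},|x|^{-A}\big),
\]
with $I_1$ supported on $|xu|\asymp1$. The same bounds hold for derivatives in $\log x$ and $M\rho$. Partial integration in $x$ and $y$ bounds the contribution of $I_2$ by $|M|_v^{-1}(M/T)^A(1+|t_\chi|)^{-A}$, which is acceptable.

For $I_1$, fix $u$, restrict smoothly to $|\rho|\asymp\varrho$, and substitute $x=x'/\rho^2$. Then $|x'|\asymp X:=\varrho^2/|u|$. Separate the variables in the amplitude by a Fourier series. We are left with the product of an integral of $\psi(x')\chi(x')$ and an integral of $\mu(\frac{1+\rho}{1-\rho})\chi(\rho)^{-2}$. Write $\langle r\rangle=r+1/r$. By Lemma \ref{sp}(1), this product is
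\[
\ll\frac{|\varrho|_v}{|1+X|_v^{1/2}|1+T\varrho|_v^{1/2}}\Big\langle\frac{1+X}{1+|t_\chi|}\Big\rangle^{-A}\Big\langle\frac{1+T\varrho}{1+|t_\chi|}\Big\rangle^{-A}.
\]
Integrating over $|u|\ll1$, and adjusting $A$, we get
\[
\Big|\frac{\varrho}{1+T\varrho}\Big|_v\Big\langle\frac{1+T\varrho}{1+|t_\chi|}\Big\rangle^{-A}\log\frac2\varrho.
\]
Sum over dyadic $\varrho\le1/M$.
\end{proof}

\section{Test Vectors for the Second Moment}\label{vectors}

\subsection{A Neighborhood of the Identity}
Let $Y\ge1$ and $y=|Y|_v$. Consider the basis
\begin{gather*}
X_1=\frac{E_{13}}Y,\quad X_2=\frac{E_{12}-E_{23}}Y,\quad X_3=\frac{E_{12}+E_{23}}{Y^2},\quad X_4=\frac{E_{22}}Y,\\
X_5=E_{11}-E_{33},\quad X_6=E_{21}+E_{32},\quad X_7=\frac{E_{21}-E_{32}}Y,\quad X_8=YE_{31}
\end{gather*}
of $\mathfrak{pgl}_3$. Direct computation shows that \emph{its structure constants are bounded independently of $Y$}. So the Campbell--Hausdorff formula holds uniformly in these coordinates. Let
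\[
\Omega=\Big\{\exp\sum x_iX_i:|x_i|\le c\Big\}
\]
with $c$ a small constant. Let $\Omega_0$ be defined with a smaller constant, so that $\Omega_0^2\subset\Omega$. The stabilizer $R$ of $E_{13}$ in $G$ consists of the elements
\[
r=\diag(1,\kappa,1)\,n(\alpha,\beta,\zeta),\qquad n(\alpha,\beta,\zeta)=\begin{pmatrix}1&\alpha&\zeta\\&1&\beta\\&&1\end{pmatrix}.
\]
It is unimodular, and $X_1,\dots,X_4$ span its Lie algebra. Thus
\begin{equation}\label{vol}
\mathrm{vol}_G(\Omega)\asymp\mathrm{vol}_R(\Omega\cap R)\asymp y^{-5}.
\end{equation}

Let $\omega\in\Omega$. The exponential series gives
\begin{equation}\label{entries}
|\omega_{ii}|\asymp|\det\omega|\asymp1,\quad\omega_{12},\omega_{13},\omega_{23}\ll1/Y,\quad\omega_{21},\omega_{32}\ll1,\quad\omega_{31}\ll Y.
\end{equation}
The matrix $X=\omega^{-1}E_{13}\omega$ equals $Y(X_1+\sum O(c)X_i)$, so
\begin{equation}\label{tube}
|X_{13}|\asymp1,\quad X_{12},X_{23}\ll1,\quad X_{11},X_{33}\ll Y,\quad X_{12}+X_{23}\ll1/Y.
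\end{equation}
Finally, coordinates of the second kind give
\begin{equation}\label{second kind}
\omega=\diag(\lambda,\kappa_1,1/\lambda)\,n(\alpha_1,\beta_1,\zeta_1)\,\omega^-.
\end{equation}
Here $\omega^-$ is lower unipotent, $|\lambda|\asymp|\kappa_1|\asymp1$, the numbers $\kappa_1-1,\alpha_1,\beta_1$ are $O(1/Y)$, and $\alpha_1+\beta_1\ll1/Y^2$.

\subsection{The Vectors}
When $F=\BC$, the derivatives $\pi(X)$ and $\mathsf L_Xf(g)=\partial_tf(\exp(tX)g)|_{t=0}$ are taken holomorphically in $t$, so they are $F$-linear in $X$.

Let $Y_0$ be a large constant, and assume $Y=1$ or $Y\ge Y_0$. Let $W_0\in\pi$ be smooth. If $Y=1$, put $W^\sharp=W_0$. If $Y\ge Y_0$, put $\mathsf a=\diag(Y^{-2},1,Y^2)$ and
\begin{equation}\label{Wflat}
W^\flat=\iint k(x)k(z)\,\pi(\exp(zX_1+xX_2)\mathsf a)W_0\,\nd x\,\nd z,\qquad W^\sharp=\pi(X_3)W^\flat.
\end{equation}

\begin{lem}\label{reproduce}
The vector $W^\sharp$ is a sum of $O(1)$ vectors $\pi(f)W_1$ with the following properties.

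{\rm(1)} $\|W_1\|^2\ll y^{-4}$, and each Sobolev norm of $W_1$ is $\ll Y^{O(1)}$. The constants are controlled by Sobolev norms of $W_0$.

{\rm(2)} $f\ll y^51_{\Omega_0}$. If $Y\ge Y_0$, then $f=\mathsf L_{X_3}f^\flat$, where $f^\flat$ is $C^1$, and $f^\flat$ and all $\mathsf L_{X_i}f^\flat$ are $\ll y^51_{\Omega_0}$.
\end{lem}
\begin{proof}
Call a vector admissible if it is a sum of $O(1)$ integrals like $W^\flat$, with $k(x)k(z)$ replaced by a function from a bounded subset of $C_c^\infty(F^2)$, and $W_0$ by one of its derivatives of bounded order.

Conjugation by $\mathsf a^{-1}$ takes $zX_1+xX_2$ to $Y^3zE_{13}+Yx(E_{12}-E_{23})$. By \eqref{mc}, with $s=\frac{25}{32}-\ve$, an admissible vector has squared norm
\begin{align*}
&\ll y^{-4}\iint\prod_\pm\big(1+|x|_v+|z\pm x^2/2|_v\big)^{-s}\nd z\,\nd x\\
&\ll y^{-4}\int(1+|x|_v)^{2-4s}\nd x\ll y^{-4},
\end{align*}
since $s>\frac34$. So admissible vectors satisfy (1).

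Admissibility is preserved by differentiation along $X_i$, and along $\sqrt{-1}X_i$ if $F=\BC$. Indeed, moving the derivative past $\exp(zX_1+xX_2)$ gives a combination of the $X_j$ whose coefficients are bounded polynomials in $x,z$. The terms with $j=1,2$ are integrated by parts. For $j\ge3$, the matrix $\mathsf a^{-1}X_j\mathsf a$ is bounded.

In the coordinates $(x_i)$, write the Dirac mass at $0$ as a finite sum of derivatives of fixed $C^1$ functions of small support. Apply it to $\pi(\exp\sum x_iX_i)W^\flat$. Coordinate derivatives are combinations of invariant derivatives with uniformly smooth coefficients. With \eqref{vol}, this expresses $W^\flat$ as a sum of vectors $-\pi(f^\flat)W_1$ with $W_1$ admissible. Now apply $\pi(X_3)$. For $Y=1$, use the same formula on $W_0$.
\end{proof}

Let $\sm=\pm1$. Say that $\chi$ has \emph{size} $(Y,\sm)$ in either of two cases: $Y=1$ and $|t_\chi|\le Y_0^4$; or $Y\ge Y_0$, $Y^4\le|t_\chi|\le16Y^4$, and $\sm t_\chi$ is a square in $F$. Put
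\[
\sW(p,q)=W^\sharp\begin{pmatrix}0&p\\\sm&q\end{pmatrix}.
\]

\begin{lem}\label{FJlower}
There are two fixed vectors $W_0$, one for $Y=1$ and one for $Y\ge Y_0$, both compactly supported on $U_2\backslash\GL_2$, with the following property. The function $\sW$ is supported on $|p|\asymp Y^6$, and for $\chi$ of size $(Y,\sm)$,
\[
\int\Big|\int\sW(p,q)\chi(p)|p|_v^{-1/2}\nd^\times p\Big|^2\nd q\gg y^{-9}.
\]
\end{lem}
\begin{proof}
For $Y=1$, take $\sW$ to be a narrow non-negative bump at $(1,1)$. For $Y\ge Y_0$, let $W_0\left(\begin{smallmatrix}p&0\\m&q\end{smallmatrix}\right)=V_0(p)V_0(q)f_0(m)$, with $f_0$ as before. Here $V_0\in C_c^\infty(F^\times)$ is radial and equals $1$ on $\frac12\le|x|\le32$. Then
\[
(\pi(\mathsf a)W_0)\begin{pmatrix}0&p\\\sm&q\end{pmatrix}=\psi(p/q)V_0(p/qY^4)V_0(q/Y^2).
\]
On such functions, $n(\alpha,\beta,\zeta)$ acts by the shift $q\mapsto q+\sm\alpha$ followed by multiplication by $\psi(\sm\zeta+q\beta)$. In \eqref{Wflat} we have $\alpha=-\beta=x/Y$ and $\zeta\ll1/Y$. Expanding $p/(q+\sm\alpha)$, we find $\sW(qx,q)=\psi(x)\mathcal A(x,q)$, where
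\[
\mathcal A(x,q)=-2\pi i\,\frac{q-\sm x/q}{Y^2}\,\hat k\Big(\frac{q+\sm x/q}Y\Big)V_0\Big(\frac x{Y^4}\Big)V_0\Big(\frac q{Y^2}\Big)+O\Big(\frac1Y\Big)
\]
and $\hat k(\xi)=\int k(x)\psi(-x\xi)\nd x$. The function $\mathcal A$ is supported on $|x|\asymp Y^4$, $|q|\asymp Y^2$, and its $j$-th derivatives in $\log x$ are $O(Y^j)$.

If $|q-\sqrt{\sm t_\chi}|$ is at most a small multiple of $Y$, then $|\mathcal A(-t_\chi,q)|\gg1$. For these $q$, Lemma \ref{sp}(2) shows that the $p$-integral has modulus $\gg y^{-3}y^{-2}$. They form a set of measure $\gg y$.
\end{proof}

\part{Proof of Theorem \ref{main}}

\section{Setup}\label{setup}
In this section we deduce Theorem \ref{main} from Theorem \ref{second}. Choose the data of \S\ref{hankel} at each $v|\infty$, and let $h,\tilde h$ be the products of the local weights. Let $\sigma$ run over the generic automorphic spectrum of $\PGL_2$ unramified at the finite places. Put $\mathcal L(\sigma)=L(1,\mathrm{Ad}\,\sigma)$ for cuspidal $\sigma$, and $\mathcal L(\sigma)=|L(1,\chi^2)|^2$ for $\sigma$ induced from $\chi\in\CX$.

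The next inequality comes from the reciprocity formula of \cite{Kwa,Wu,Yan}. We recall the derivation in order to bound the degenerate terms.

\begin{prop}\label{recip}
We have
\[
\int\frac{L(\frac12,\pi\otimes\sigma)}{\mathcal L(\sigma)}h(\sigma)\nd\sigma\ll1+\int_\CX\big|L(\tfrac12,\pi\otimes\chi)L(\tfrac12,\bar\chi)\tilde h(\chi)\big|\nd\chi.
\]
\end{prop}
\begin{proof}
At $v\nmid\infty$, translate the spherical vector by $\diag(\delta_v^{-2},\delta_v^{-1},1)$, where $\delta_v$ generates $\mathfrak D_v$, and normalize it so that $W_v(1)=1$. Let $\varphi^\circ,\varphi\in\pi$ have these finite components, and the components $W_v^\circ,W_v$ of \S\ref{hankel} at infinity. Consider
\[
\mathcal P=\int_{F^\times\backslash\BA^\times}\int_{F\backslash\BA}\varphi(n_{12}(x)\sz(a))\psi(-x)\nd x\,\nd^\times a.
\]
This is the pairing of $\otimes\phi_v$ with the Whittaker coefficient of the rapidly decreasing function $g\mapsto\int\varphi^\circ(\sz(a)g)\nd^\times a$ on $\PGL_2$. Expand that function spectrally. Its coefficients are Rankin--Selberg integrals at $s=\frac12$, with Archimedean factors $\langle\phi_v,W'_v\rangle$. The comparison of Petersson and Kirillov norms \cite[\S2.2]{MV} then shows that $\mathcal P$ is the left side of the proposition, with $\nd\sigma$ suitably normalized.

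Now expand along $U_{13}$, and then along $U_{23}$. This gives
\begin{equation}\label{partial}
\int_{F\backslash\BA}\varphi(n_{12}(x)g)\psi(-x)\nd x=\sum_{u\in F}\sum_{\alpha\in F^\times}W_\varphi(\sz(\alpha)n_{32}(u)g).
\end{equation}
Put $\Psi(a,u)=\sum_\alpha W_\varphi(\sz(\alpha a)n_{32}(u))$. By cuspidality, it decays rapidly in $|a|_\BA+|a|_\BA^{-1}$. It is Schwartz in $u\in\BA$, because right translation by $n_{13}(x)$ multiplies it by $\psi(-ux)$. So
\[
Z(s,\chi,u)=\int_{F^\times\backslash\BA^\times}\Psi(a,u)\chi(a)|a|_\BA^{s-1}\nd^\times a
\]
is entire in $s$, Schwartz in $u$, and rapidly decreasing in $\chi$. By \eqref{partial} and Mellin inversion, for $s=-1$,
\[
\mathcal P=Z(1,1,0)+\int_\CX\int_{\BA^\times}Z(s,\chi,u)\bar\chi(u)|u|_\BA^{1-s}\nd^\times u\,\nd\chi.
\]
Continue the inner Tate integral to $s=\frac12$. We cross one pole, at $\chi|\ |^s=1$, whose residue is a constant times $\int_\BA Z(0,1,u)\nd u$. At finite places $W_v(\sz(a)n_{32}(u))=W_v(\sz(a))1_{\mathfrak D_v}(u)$. Hence at $s=\frac12$ the Tate integral has modulus $\doteq|L(\frac12,\pi\otimes\chi)L(\frac12,\bar\chi)\tilde h(\chi)|$.

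The first degenerate term is $Z(1,1,0)\doteq L(1,\pi)\prod\|\phi_v\|^2\ll1$.

For the second, let $g^\vee$ be the conjugate of ${}^tg^{-1}$ by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This automorphism takes $U_{32}$ to $U_{13}$, and is $g\mapsto g/\det g$ on $\GL_2$. Integrating \eqref{partial} over $U_{32}(F)\backslash U_{32}(\BA)$ shows that $\int Z(0,1,u)\nd u$ is the value $Z(1,1,0)$ for the form $\varphi^\vee(g)=\varphi(g^\vee)$. It is therefore a constant times $\prod\langle\phi_v^\vee,\phi_v\rangle$, where $\phi_v^\vee(g)=\int W_v^{\circ\vee}(\sz(z)g)\nd^\times z$.

The map $W\mapsto W^\vee$ is an isometry that exchanges the actions of $\sz(z)$ and $\sz(1/z)$. By Plancherel in $z$, for almost every character $\omega$ the $\omega$-component of $W_v^{\circ\vee}$ has the same norm as the $\omega^{-1}$-component of $W_v^\circ$. Fatou's lemma, as $\omega\to1$, gives $\|\phi_v^\vee\|\le\|\phi_v\|$. So this term is also $O(1)$.
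\end{proof}

By the approximate functional equation and Lemma \ref{sieve}, $\int_{\CX(Q)}|L(\frac12,\chi)|^2\nd\chi\ll\RN(Q)^{1+\ve}$. Combine this with Theorem \ref{second}, Lemma \ref{hdual}, and Cauchy--Schwarz. The right side in Proposition \ref{recip} is then
\[
\ll1+\RN(T)^{-1+\ve}\RN(T/M)^{9/8}.
\]
Every term on the left is non-negative: by \cite{Lap} for cuspidal $\sigma$, and because $L(\frac12,\pi\otimes\sigma)=|L(\frac12,\pi\otimes\chi)|^2$ otherwise. Also $\mathcal L(\sigma)\ll\RN(T)^\ve$ in our windows (see \cite[\S3]{Qi2}), except on a compact part of the continuous spectrum, which contributes $O(1)$ to $\mathcal M(T,M)$.

Take $\mu_v=|\ |_v^{iT_v}$. If $T_v\ge T_0$ and $M_v\le T_v/2$ for all $v$, Lemma \ref{hlower} now gives \eqref{main1}. In general, cover each local window by a bounded window and $O(\log2T_v)$ windows of this kind, with $M'_v\ll M_v$ and $T'_v/M'_v\ll T_v/M_v$. For a bounded window use the second assertion of Lemma \ref{hlower}. This proves \eqref{main1}. Covering by windows of half-length $T_v^{1/9}$ gives \eqref{main2}, and hence the first bound in Corollary \ref{cor}.

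With $\mu_v=\chi_v$ where $t_{\chi,v}$ is large, the same argument gives
\[
\int_{-1}^1|L(\tfrac12+it,\pi\otimes\chi)|^2\nd t\ll\mathrm C(\chi)^{10/9+\ve}.
\]
By the functional equation, $|L(\frac12,\pi\otimes\chi)|^2$ is at most $\mathrm C(\chi)^\ve$ times one plus such an integral over $|t|\le\mathrm C(\chi)^\ve$, as in \cite[Lemma 3]{HB}. This gives the rest of Corollary \ref{cor}.

\section{First Reductions}\label{reductions}
It remains to prove Theorem \ref{second}. For fixed $V\in C_c^\infty(\BR_+)$ put
\[
\mathscr D_N(\chi)=\sum_{\mathfrak n}\lambda_\pi(\mathfrak n)\chi(\mathfrak n)\RN\mathfrak n^{-1/2}V(\RN\mathfrak n/N).
\]
Let $\CX(Y,\sm)$ consist of the $\chi$ for which $\chi_v$ has size $(Y_v,\sm_v)$ at each $v|\infty$. On this set $\mathrm C(\chi)\asymp\NY^4$. By the approximate functional equation \cite[\S5.2]{IK}, Mellin inversion, and dyadic decomposition, it suffices to show
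\begin{equation}\label{goal}
\int_{\CX(Y,\sm)}|\mathscr D_N(\chi)|^2\nd\chi\ll\NY^{5+\ve}\RN(Q)^\ve
\end{equation}
for $\NY^4\ll\RN(Q)^{1+\ve}$ and $N\ll\NY^6\RN(Q)^\ve$. Lemma \ref{sieve} gives this if $N\le\NY^5$. It also does so if $N\ge\NY^7$, since then $N\ll\RN(Q)^{7\ve}$. So assume
\begin{equation}\label{K}
\NY^{-1}\le K:=\NY^6/N\le\NY.
\end{equation}

\subsection{Fourier--Jacobi Coefficients}
Extend $\sm$ to an id\`ele by letting $\sm_v=\delta_v^{-1}$ at finite places. Then $\psi_\sm(x)=\psi(\sm x)$ is unramified there. Put $\mathsf t=\diag(\sm,1,1)$ and $\Gamma=\mathsf t^{-1}G(F)\mathsf t$. For a subgroup $H$ write $\Gamma_H=\Gamma\cap H(\BA)$. We regard $\varphi\in\pi$ as the function $g\mapsto\varphi(\mathsf tg)$ on $\Gamma\backslash G(\BA)$, and define
\[
\mathsf J\varphi(r)=\int_{\sm^{-1}F\backslash\BA}\varphi(n_{13}(\zeta)r)\psi_\sm(-\zeta)\nd\zeta.
\]
Let $R_K$ be the part of $R(\BA)$ where $|\kappa|_\BA\asymp K$. It is compact modulo $\Gamma_R$. Let $\varphi^\sharp$ be spherical at the finite places, with components $W_v^\sharp$ at infinity.

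\begin{prop}\label{FJ}
Under \eqref{K},
\[
\int_{\Gamma_R\backslash R_K}|\mathsf J\varphi^\sharp(r)|^2\nd r\ll\NY^{-4+\ve},
\]
with polynomial dependence on Sobolev norms of the $W_{0,v}$.
\end{prop}

Let us deduce \eqref{goal}. Put $\sW(p,q)=W_{\varphi^\sharp}\left(\begin{smallmatrix}0&p\\\sm&q\end{smallmatrix}\right)$. In the Whittaker expansion over $U_2(F)\backslash\GL_2(F)$, the operator $\mathsf J$ keeps the matrices with bottom row $(1,u)$. Apply Parseval in the $(2,3)$ entry, and unfold the $u$-sum against the $(1,2)$ entry. The integral in Proposition \ref{FJ} becomes
\begin{equation}\label{parseval}
\doteq\int_{\substack{F^\times\backslash\BA^\times\\|\kappa|_\BA\asymp K}}\int_\BA\Big|\sum_{\alpha\in F^\times}\sW(\alpha\kappa,q)\Big|^2\nd q\,\frac{\nd^\times\kappa}{|\kappa|_\BA}.
\end{equation}
The finite part of $\sW(p,q)$ is a constant times $\lambda_\pi(\mathfrak n)/\RN\mathfrak n$, with $\mathfrak n=(p)\mathfrak D^2$, if $q\in\mathfrak D^{-1}\widehat\CO$. Otherwise it is zero.

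Take $W_{0,v}$ from Lemma \ref{FJlower}. Multiplying its restriction to $\GL_2$ by $|\det|_v^{i\tau}$ multiplies $\sW_v$ by $|p|_v^{i\tau}$, up to a constant of modulus one. The Sobolev norms grow polynomially in $\tau$. Since $\RN\mathfrak n\doteq|\alpha\kappa|_\infty/|\kappa|_\BA$, Mellin inversion shows that \eqref{parseval} remains $O(\NY^{-4+\ve})$ when $V(\RN\mathfrak n/N)$ is inserted in the $\alpha$-sum.

After this insertion the condition $|\kappa|_\BA\asymp K$ is automatic. Plancherel in $\kappa$ and Lemma \ref{FJlower} bound the resulting expression below by $\NY^{-9}\int_{\CX(Y,\sm)}|\mathscr D_N|^2$. This proves \eqref{goal}.

\subsection{A Poincar\'e Series}
From now on $\Omega$ and $\Omega_0$ denote the products of the local sets with $G(\widehat\CO)$. Put $y_v=|Y_v|_v$ for $v|\infty$, and $y_v=1$ otherwise. For $r\in R_K$ with coordinates $(\kappa,\alpha,\beta,\zeta)$, define
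\begin{gather*}
a_v=\max(|\alpha|_v,1/y_v),\quad b_v=\max(|\beta|_v,1/y_v),\quad d_1=\prod_{v\nmid\infty}a_v,\quad d_2=\prod_{v\nmid\infty}b_v,\\
\CV_1=K^{-2}\prod_vy_va_v^2\max(1,a_v),\qquad\CV_2=K^2\prod_vy_vb_v^2\max(1,b_v).
\end{gather*}
The \emph{lifts} of $r$ are the elements of $\Gamma_{U_3}r$, taken modulo $U_{13}(\BA)$. They correspond to the pairs in $(\alpha+\kappa\sm^{-1}F)\times(\beta+\kappa^{-1}F)$. Let $\CV(r)$ be the infimum of $\min(1,\CV_1,\CV_2)$ over the lifts. By \eqref{K}, $\CV(r)\ge\NY^{-3}$.

Fix $\CV=2^{-j}\le1$. Let $\Theta$ be $\overline{\mathsf J\varphi^\sharp}$ on the set of $r\in R_K$ with $\CV\le\CV(r)<2\CV$, and zero elsewhere. It is left $\Gamma_R$-invariant, and transforms by $\overline{\psi_\sm}$ under $U_{13}(\BA)$. It suffices to bound its norm $\|\Theta\|$ on $\Gamma_R\backslash R(\BA)$.

By Lemma \ref{reproduce}, $\varphi^\sharp$ is a sum of $O(1)$ forms $\pi(f)\varphi_1$. Here $f=\otimes f_v$, and $f_v$ is the indicator function of $G(\CO_v)$ at finite places. Put
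\[
\tilde\Theta(g)=\int_{R(\BA)}\Theta(r)f(r^{-1}g)\nd r,\qquad P(g)=\sum_{\gamma\in\Gamma_R\backslash\Gamma}\tilde\Theta(\gamma g).
\]
Then $\|\Theta\|^2\doteq\int\Theta\varphi^\sharp$ is a sum of $O(1)$ integrals $\int_{\Gamma\backslash G(\BA)}P\varphi_1$. Proposition \ref{FJ} follows by Cauchy--Schwarz from the next two statements.

\begin{lem}\label{mass}
The integral of $|\varphi_1|^2$ over the set where $P\ne0$ is $\ll\CV\,\NY^{-4+\ve}$.
\end{lem}

\begin{prop}\label{Pnorm}
We have $\|P\|^2\ll\CV^{-1}\NY^\ve\|\Theta\|^2$.
\end{prop}

\begin{proof}[Proof of Lemma \ref{mass}]
For $\CV=1$ use Lemma \ref{reproduce}(1). Otherwise each point in question is represented by $g=r\omega$, with $\omega\in\Omega$ and with $\CV_1<2\CV$ or $\CV_2<2\CV$ at $r$.

Suppose $\CV_2<2\CV$. Fix the dyadic sizes of $d_2$ and of $b_v$ for $v|\infty$; there are $O(\NY^\ve)$ choices. We have $e_2g=\kappa(0,1,\beta)\omega$. By \eqref{entries}, at infinity $(0,1,\beta)\omega$ lies in a box $\mathcal B$ with radii $\asymp y_vb_v,\ \max(1,b_v),\ b_v$. In the definition of $E(\mathsf tg,s)$ keep only $\xi\in F^\times e_2$. This gives $E(\mathsf tg,s)\gg(K^2d_2^3)^{-s}$.

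Apply \eqref{RS} with $s=1+\ve$. By H\"older, $I(1+\ve)\le I(1)^{1-\ve}I(2)^\ve$. Lemma \ref{reproduce}(1) gives $I(1)\ll\mathrm{vol}(\mathcal B)\NY^{-4}$ and $I(2)\ll\NY^{O(1)}$. So these points contribute
\[
\ll\frac{\mathrm{vol}(\mathcal B)K^2d_2^3}{\NY^{4-\ve}}\asymp\CV_2\NY^{-4+\ve}.
\]
If $\CV_1<2\CV$, use instead $g^{-1}e_2=\kappa^{-1}\omega^{-1}\,{}^t(-\alpha,1,0)$ and the form $\varphi_1({}^tg^{-1})$.
\end{proof}

\section{Counting the Overlaps}\label{counting}
Unfolding gives
\begin{equation}\label{unfold}
\|P\|^2=\int_{\Gamma_R\backslash R(\BA)}\overline{\Theta(r)}\sum_{\gamma\in\Gamma_R\backslash\Gamma}\int_{R(\BA)}\Theta(r')\mathsf F(r'^{-1}\gamma r)\nd r'\,\nd r,
\end{equation}
where $\mathsf F(g)=\int\overline{f(\omega)}f(g\omega)\nd\omega\ll\NY^51_\Omega(g)$. By \eqref{vol},
\begin{equation}\label{Fint}
\int_{R(\BA)}|\mathsf F(r'^{-1}g)|\nd r'\ll1.
\end{equation}
By \emph{Schur's test} we mean the use of $2|\Theta(r)\Theta(r')|\le|\Theta(r)|^2+|\Theta(r')|^2$, the symmetry $(r,r',\gamma)\mapsto(r',r,\gamma^{-1})$, and \eqref{Fint}.

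A term of \eqref{unfold} contributes only if, in $\GL_3(\BA)$,
\begin{equation}\label{relation}
\gamma r=zr'\omega,\qquad r,r'\in R_K,\quad z\in\BA^\times,\quad\omega\in\Omega.
\end{equation}
Determinants give $|z|_\BA\asymp1$. The coset $\Gamma_R\gamma$ is determined by the rank one matrix
\[
X=(\gamma r)^{-1}E_{13}\gamma r=\omega^{-1}E_{13}\omega.
\]
This matrix satisfies \eqref{tube} at infinity, and $\|X\|_v=1$ at finite places. In local statements we often omit $v$. At finite places, $\ll$ and $\asymp$ between local sizes mean $\le$ and $=$.

\subsection{The Degenerate Terms}
\begin{lem}\label{degenerate}
For each $r$, only $O(1)$ cosets satisfy \eqref{relation} with $X_{31}=0$.
\end{lem}
\begin{proof}
Write $X=pq$, with the column $p=(\gamma r)^{-1}e_1=z^{-1}\omega^{-1}e_1$ and the row $q=e_3\gamma r=ze_3\omega$. Then $qp=0$. It suffices to count the lines through $p$ and $q$, as the remaining rational scalar has prescribed size at every place. Either $q_1=0$ or $p_3=0$. Apart from the standard flag, there are two symmetric cases: $q_1=0\ne q_2$, and $p_3=0\ne p_2$.

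Take the first. Here $q_2\in\kappa F^\times$ and $|q_2|_v\ll|z|_v$, so $K\ll1$.

Suppose $p_3\ne0$. The equation $q_2p_2=-q_3p_3$ gives $|p_3|_v\ll|q_2/z^2|_v$ at all places. As $p_3\in\sm F^\times$, we get $K\asymp1$. Then $r$ lies in a fixed compact set modulo $\Gamma_R$, and $p,q$ have bounded height. This leaves $O(1)$ lines.

Suppose $p_3=0$. Then $p_2=0$, so $|q_2/q_3|_v\ll1/y_v$ at infinity by \eqref{tube}. Two non-proportional such rows satisfy $q_2q_3'-q_3q_2'\in\kappa F^\times$. The proof of Lemma \ref{count} allows $O(1+1/(K\NY))$ lines, which is $O(1)$ by \eqref{K}.
\end{proof}

By Schur's test, these terms contribute $O(\|\Theta\|^2)$.

\subsection{The Big Cell}
Each remaining coset is uniquely of the form $\Gamma_Rw_c\nu$, with $\nu\in\Gamma_{U_3}$ and $c\in\sm^2F^\times$. Here $w_c\in\Gamma$ is antidiagonal with middle entry $1$, and $w_c^{-1}E_{13}w_c=cE_{31}$. Let $D=\{\diag(1,\kappa,1)\}$. Unfolding $\nu$, these terms give
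\begin{equation}\label{big}
\sum_c\int_{\Gamma_D\backslash R(\BA)}\int_{R(\BA)}\overline{\Theta(r)}\Theta(r')\mathsf F(r'^{-1}w_cr)\nd r'\,\nd r.
\end{equation}
The $r$-integral consists of an integral over $\Gamma_RU_{13}(\BA)\backslash R(\BA)$, a sum over lifts, and an integral over $\zeta\in\BA$. Put $\zeta^*=\zeta-\alpha\beta$ and
\begin{align*}
Z_1&=\max(a,|\zeta|_v),\quad Z_2=\max(b,|\zeta^*|_v)&&(v\nmid\infty),\\
Z_1&=|\zeta|_v,\quad Z_2=|\zeta^*|_v,\quad\Delta=\max(Z_1,Z_2,y|\alpha+\beta|_v)&&(v|\infty).
\end{align*}
Primed letters denote the same quantities for $r'$.

\begin{lem}\label{geometry}
At a place $v$, suppose that $wr=zr'\omega$, where $\omega\in\Omega_v$ and $w$ is antidiagonal with $w_{22}=1$. Put $c=w_{31}/w_{13}$.

{\rm(1)} $a\ll Z_1$, $b\ll Z_2$, $ab\ll\max(Z_1,Z_2)$, and $|c|_vZ_1Z_2\asymp1$.

{\rm(2)} $|z|_v\asymp|w_{31}|_vZ_1\asymp|w_{13}|_v/Z_2$.

{\rm(3)} If $v\nmid\infty$, then $a'=aZ_2/Z_1$ and $b'=bZ_1/Z_2$.

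{\rm(4)} If $v|\infty$, then $\Delta'\asymp\Delta$, and
\begin{equation}\label{thin}
|\alpha/\zeta+\beta/\zeta^*|_v\ll1/y,\quad\text{that is,}\quad|(\alpha+\beta)\zeta-\alpha^2\beta|_v\ll Z_1Z_2/y.
\end{equation}

{\rm(5)} If $a'\asymp a$ and $b'\asymp b$, then $Z_1\asymp Z_2$.
\end{lem}
\begin{proof}
We have
\begin{equation}\label{X}
X=c\,r^{-1}E_{31}r=c\cdot{}^t(-\zeta^*,-\beta,1)(1,\alpha,\zeta).
\end{equation}
So (1) and \eqref{thin} follow from \eqref{tube}, or from $\|X\|_v=1$, together with $\alpha\beta=\zeta-\zeta^*$.

For (2), compare the last rows of the two sides of $wr=zr'\omega$, and the first columns of their inverses. Applying (2) also to $w^{-1}r'=z^{-1}r\omega^{-1}$ gives $Z_1'\asymp Z_2$ and $Z_2'\asymp Z_1$.

For (3), determinants and (2) give $|\kappa/z\kappa'|_v=Z_1/Z_2$. Now compare the middle rows, and the middle columns of the inverses.

Let $v|\infty$. Row reduction writes $wr$ as a diagonal matrix, times $n(\tilde\alpha,\tilde\beta,*)$, times a lower unipotent matrix, where
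\[
\tilde\alpha=\alpha\zeta^*/\zeta,\qquad\tilde\beta=\beta\zeta/\zeta^*.
\]
By \eqref{second kind}, also $\tilde\alpha=\alpha'\kappa_1/\lambda+\alpha_1$ and $\tilde\beta=\beta'/(\kappa_1\lambda)+\beta_1$. Moreover
\[
\tilde\alpha+\tilde\beta+\alpha+\beta=(\zeta+\zeta^*)(\alpha/\zeta+\beta/\zeta^*).
\]
With (1) and \eqref{thin}, these give $|(\alpha'+\beta')/\lambda+\alpha+\beta|_v\ll\max(Z_1,Z_2)/y$. Hence $\Delta'\asymp\Delta$.

At finite places (5) follows from (3). At infinity, suppose $Z_1/Z_2$ is large. Then $|\alpha\beta|_v\asymp Z_1$, so $|\beta|_v\gg1$, and $b'\asymp|\tilde\beta|_v\asymp bZ_1/Z_2$. This contradicts $b'\asymp b$. The case of large $Z_2/Z_1$ is symmetric.
\end{proof}

For a term of \eqref{big}, part (2) gives $\prod_vZ_1\asymp\prod_vZ_2\asymp1$. Together with (1), this shows
\begin{equation}\label{dbound}
d_i\ll\prod_{v|\infty}Z_i^{-1}\ll\NY,
\end{equation}
and that all our parameters are bounded above and below by powers of $\NY$, up to constants. Divide the terms into $O(\NY^\ve)$ \emph{classes}, by fixing the dyadic sizes of $d_1,d_2$ and of $a,b,Z_1,Z_2,\Delta$ at each $v|\infty$. Define the \emph{weight} of a term, or of its class, by
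\[
\varpi=\Big(d_1d_2\prod_{v|\infty}\Delta\Big)^{-1}.
\]
By (3) and (4), the weight has the same order of magnitude at $r$ and at $r'$.

\begin{lem}\label{weight}
For a fixed lift and class, the measure of the contributing $\zeta\in\BA$, summed over $c$, is $\ll\varpi\NY^\ve$.
\end{lem}
\begin{proof}
By (1), there is an integral ideal $\mathfrak e$, of norm $\ll\NY^2$, with $\RN\mathfrak e_v=\max(Z_1,Z_2)/ab$ at each finite place. Given $\mathfrak e$, the divisor bound leaves $O(\NY^\ve)$ choices for the finite $Z_1,Z_2$. Each choice leaves $O(1)$ values of $c$. The measure of $\zeta_v$ is at most $\min(Z_1,Z_2)$ at a finite place. At infinity it is $O(Z_1Z_2/\Delta)$, by \eqref{thin}. Since $\prod_vZ_1Z_2\asymp1$, the product of these measures is $O(\varpi/\RN\mathfrak e)$. Sum over $\mathfrak e$.
\end{proof}

\begin{lem}\label{lifts}
If $\Theta(r)\ne0$, then $O(1+\CV^{-1/3}/\varpi)$ lifts of $r$ occur in a class of weight $\varpi$.
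\end{lem}
\begin{proof}
All products in this proof are over $v|\infty$. By Lemma \ref{count}, there are $O(1+A_1)$ choices of $\alpha$ and $O(1+A_2)$ choices of $\beta$, where
\[
A_1=K^{-1}d_1^2\prod a,\qquad A_2=Kd_2^2\prod b.
\]
Now $A_1A_2\varpi^2=\prod ab/\Delta^2\ll1$. By the symmetry $(\alpha,Z_1,K)\leftrightarrow(\beta,Z_2,1/K)$, we may assume $A_1\varpi\ll1$.

Given $\alpha$, each $\beta_v$ lies in a ball of radius $O(Z_2\Delta/yZ_1)$. If $Z_2\gg Z_1$, this is clear from $|\alpha+\beta|_v\le\Delta/y$. If $Z_2/Z_1$ is small, it follows from \eqref{thin}, which gives
\[
|\beta|_v\ll\frac{Z_2}{Z_1}\Big(|\beta|_v+\frac\Delta y\Big)+\frac{Z_2}y.
\]
So for each $\alpha$ there are $O(1+B)$ choices of $\beta$, where $B=Kd_2^2\prod Z_2\Delta/yZ_1$. By \eqref{dbound},
\[
B\varpi\ll\frac K{\NY\,d_1\prod Z_1}.
\]
Using $1/y\le a\ll Z_1$, \eqref{dbound}, and \eqref{K}, we deduce
\[
A_1B\varpi\ll\frac{d_1}{\NY}\ll1,\qquad(B\varpi)^3\CV_1\ll\frac K{\NY^2}\prod\frac{a^2\max(1,a)}{Z_1^3}\ll\frac K{\NY}\ll1.
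\]
If any lift occurs, then $\CV_1\gg\CV$. Thus $(1+A_1)(1+B)\ll1+\CV^{-1/3}/\varpi$.
\end{proof}

Let $\CS$ be the set of $r$ such that some element of $U_{13}(\BA)r$ occurs in a non-zero term of \eqref{big} of weight at least $1/\CV$. If $r\notin\CS$ or $r'\notin\CS$, then $\varpi\ll1/\CV$ at both ends of the term. By Schur's test and Lemmas \ref{weight} and \ref{lifts}, all such terms contribute $O(\CV^{-1}\NY^\ve\|\Theta\|^2)$.

It remains to bound \eqref{big} with $\Theta$ replaced by $\Theta_\CS=\Theta1_\CS$. Norms of $\Theta_\CS$ and its pieces will be taken on $\Gamma_DU_{13}(\BA)\backslash R(\BA)$. By Lemma \ref{lifts}, each point has $O(\NY^\ve)$ lifts in $\CS$, so
\begin{equation}\label{Snorm}
\|\Theta_\CS\|^2\ll\NY^\ve\|\Theta\|^2.
\end{equation}

\section{Completion: Proof of Proposition \ref{Pnorm}}

\subsection{Reduction to $\SL_2$}
Let $H\simeq\GL_2$ be the centralizer of $E_{22}$, embedded in the four corners. Its center is $D$. Define $\tilde\Theta_\CS$ as we defined $\tilde\Theta$, and put
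\[
P_H(g)=\sum_{\gamma\in\Gamma_{R\cap H}\backslash\Gamma_H}\tilde\Theta_\CS(\gamma g).
\]
The squared norm of $P_H$ on $\Gamma_H\backslash G(\BA)$ is the sum we must bound, plus the terms with $\gamma$ diagonal. There are $O(1)$ such $\gamma$, and they contribute $O(\|\Theta_\CS\|^2)$.

The \emph{type} of $r\in\CS$ consists of the values $a,b$ at all finite places, and the dyadic sizes of $a$, $b$, and $\max(|\alpha+\beta|_v,y^{-2})$ at infinity. If $g\in\Gamma_Hr\Omega$, then $ab=\|g^{-1}E_{22}g\|_v$ at finite places. So only $O(\NY^\ve)$ types contribute to a given $P_H(g)$. By Cauchy--Schwarz, it is enough to treat the part $\Theta_\tau$ of one type $\tau$.

For two elements of type $\tau$, Lemma \ref{geometry}(5) gives $Z_1\asymp Z_2=:Z$ at every place, with equality at finite places. Thus $c$ generates the square of an ideal. It follows that the $\gamma$ contributing to a given $P_H(g)$ have determinants in $O(1)$ classes modulo $F^{\times2}$. By Cauchy--Schwarz again, we may replace $\Gamma_H$ by $\Gamma_D\Gamma_{\SL_2}$, both in the sum and in the quotient.

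Put $\Theta^*(g)=\NY^5\int|\Theta_\tau(r)|1_{\Omega_0}(r^{-1}g)\nd r$. By \eqref{vol}, its norm on $\Gamma_DU_{13}(\BA)\backslash G(\BA)$ is $O(\|\Theta_\tau\|)$. Unfold once more, and integrate first along the orbits $\SL_2(\BA)g_0$. On such an orbit put $\phi(h)=\tilde\Theta_\tau(hg_0)$ and $\phi^*(h)=\Theta^*(hg_0)$. With $w(s)=\left(\begin{smallmatrix}0&-s\\1/s&0\end{smallmatrix}\right)$, define
\[
\mathcal Q=\sum_{s\in\sm^{-1}F^\times}\int_{U_{13}(\BA)\backslash\SL_2(\BA)}\overline{\phi(h)}\int_\BA\phi(w(s)n_{13}(\zeta)h)\psi_\sm(\zeta)\nd\zeta\,\nd h.
\]
In view of \eqref{Snorm} and $\CV\le1$, Proposition \ref{Pnorm} will follow from
\begin{equation}\label{Qgoal}
\mathcal Q\ll\CV^{-1/2}\NY^\ve\|\phi^*\|^2.
\end{equation}

We may take $g_0=r_0\omega_0$, with $r_0$ of type $\tau$ and $\omega_0\in\Omega_0$. We normalize $r_0$ using $U_{13}(\BA)$ on the left and $R(\widehat\CO)$ on the right. At finite places, arrange that $\zeta_0=0$, that $\alpha_0=0$ if $a=1$, and that $\beta_0=0$ if $b=1$. At infinity, arrange that $\zeta_0=0$ if $a\ge b$, and $\zeta_0^*=0$ otherwise.

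Let $S$ consist of the infinite places and the finite places with $ab>1$. Since $d_1d_2\ll\NY^2$, any factor $O(1)^{\#S}$ is $O(\NY^\ve)$.

Suppose $h_v\in U_{13}w(s)n_{13}(\zeta)$ is in the support of $\phi^*$. Lemma \ref{geometry}(2) and (5) give $|s|_v\asymp Z$ and $|z|_v\asymp1$. For $v\notin S$, this says that $h_v\in U_{13}\SL_2(\CO_v)$; moreover $\phi$ is right $\SL_2(\CO_v)$-invariant. For $v\in S$, our normalization gives $|\zeta|_v\asymp Z$. (At a finite place with $b>1$, use $Z\ge ab>a$.) So at $v\in S$ we may use the coordinates
\[
h(\lambda,q)=\diag(1/\lambda,1,\lambda)\,n_{31}(q),\qquad|\lambda|_v\asymp1,\quad q\in F_v.
\]

\subsection{Kloosterman Sums}
Split the $s$-sum into $O(\NY^\ve)$ parts, according to $|s|_v$ for $v\in S$ (dyadically at infinity). In a non-zero part, $|s|_v\asymp Z_v$ for some term joining two elements of type $\tau$.

At $v\notin S$, the $\zeta$-integral vanishes unless $|s|_v\ge1$. In that case it is the Kloosterman sum of $\psi_\sm(s(x+1/x))$ over units $x$ modulo $1/s$. Put $E=\prod_{v\in S}Z_v^{-1}\asymp\prod_{v\notin S}|s|_v$. By Lemma \ref{count}, there are $O(E)$ values of $s$. Let $c_s$ be the product of these Kloosterman sums and $\prod_{v\in S}|s|_v$. Weil's bound gives
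\[
c_s\ll\NY^\ve E^{-1/2}.
\]

At $v\in S$, use
\[
w(s)n_{13}(\zeta)h(\lambda,q)=n_{13}(-s^2/\zeta)\,h\big(\lambda',q+1/(s\lambda\lambda')\big),\qquad\lambda'=\lambda\zeta/s.
\]
Let $\hat\phi(\lambda,\xi)$ be the Fourier transform in $q\in F_S=\prod_{v\in S}F_v$. Our part of $\mathcal Q$ is then
\begin{gather*}
\doteq\iiint\overline{\hat\phi(\lambda,\xi)}\,\hat\phi(\lambda',\xi)\,\mathcal K_\xi(\lambda,\lambda')\,\nd\lambda\,\nd\lambda'\,\nd\xi,\\
\mathcal K_\xi(\lambda,\lambda')=\sum_sc_s\,\psi_{\sm,S}\Big(s\Big(\frac{\lambda'}\lambda+\frac\lambda{\lambda'}\Big)+\frac\xi{s\lambda\lambda'}\Big).
\end{gather*}
Put $\sigma_v=Z^{-1}\max(1,Z)^{-1/2}$. Let $\varrho_v(\xi)=\sigma_v$ at finite places, and $\varrho_v(\xi)=\min(\sigma_v,|\xi|_v^{-1})$ at infinity.

\begin{lem}\label{HS}
Integrating over $|\lambda|_v\asymp|\lambda'|_v\asymp1$, we have
\[
\iint|\mathcal K_\xi(\lambda,\lambda')|^2\nd\lambda\,\nd\lambda'\ll\NY^\ve\Big(1+\prod_{v\in S}\varrho_v(\xi)\Big).
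\]
\end{lem}
\begin{proof}
Take $\lambda'/\lambda$ and $1/\lambda\lambda'$ as variables. By positivity, enlarge the domain to a product, with smooth weights at infinity. Open the square. The terms $s=s'$ give $O(\NY^\ve)$.

For $s\ne s'$, put $\theta_v=|s-s'|_v/Z\ll1$. By Lemma \ref{sp}(3), or Weil's bound at finite places, the integral over the first variable is $O(\min(1,(\theta_vZ)^{-1/2}))$. At infinity, the integral over the second is $O(\min(1,Z/(\theta_v|\xi|_v)))$. So the local double integral is $O(Z\varrho_v(\xi)/\theta_v)$.

The non-zero element $1/s-1/s'$ of $\sm F$ lies in a box of volume $\asymp E\prod\theta_v$. This volume is therefore $\gg1$, which leaves $O(\NY^\ve)$ choices for the sizes of the $\theta_v$. For each choice and each $s$, there are $O(E\prod\theta_v)$ values of $s'$. Since $E\prod Z=1$, the lemma follows.
\end{proof}

\subsection{The Local Inequalities}
Put
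\[
\mathsf v_v=y\,ab\,\big(\max(1,a)\max(1,b)\big)^{1/2}.
\]
Then $\prod_{v\in S}\mathsf v_v\asymp(\CV_1\CV_2)^{1/2}\gg\CV$. By Lemma \ref{HS} and Cauchy--Schwarz, \eqref{Qgoal} is a consequence of our last lemma.

\begin{lem}
We have
\[
\iint\prod_{v\in S}\varrho_v(\xi)\,|\hat\phi(\lambda,\xi)|^2\nd\lambda\,\nd\xi\ll\|\phi^*\|^2\prod_{v\in S}\mathsf v_v^{-1}.
\]
\end{lem}
\begin{proof}
If $y_v=1$, in particular at finite places, then $Z\gg ab\ge1$ gives $\sigma_v\ll1/\mathsf v_v$. Call $v$ \emph{bad} if $\sigma_v>C/\mathsf v_v$, for a large constant $C$. Only bad places need an argument. They are Archimedean, with $Y\ge Y_0$. We shall show that $\hat\phi$ is small at low frequencies there.

Fix a bad place. Assume $a\ge b$, so that $\zeta_0=0$. The other case is symmetric, with $\alpha,\zeta$ and rows exchanged with $\beta,\zeta^*$ and columns of inverses. Put
\[
\Xi=y^2a^2b,\qquad\eta=\frac1{y\min(1,b)}\le1.
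\]

\emph{Step 1. We have $|\alpha|_v\asymp a$, $|\beta|_v\asymp b$, and}
\begin{equation}\label{local}
1/\Xi+\eta\sigma_v\ll1/\mathsf v_v.
\end{equation}
\emph{If $b<1$, then also $a\asymp b$ and $|\alpha+\beta|_v\ll a^2$ throughout the type.}

For $b\ge1$, this follows from $Z\gg ab$. Let $b<1$. Then $\mathsf v_v\le(ya)^{3/2}$ and $\sigma_v\le Z^{-3/2}$, so badness makes $Z/ya$ small. By \eqref{thin}, $|\alpha|_v\ll b+Z/y$. Hence $a\asymp b$ and $\mathsf v_v\asymp ya^2$. Badness now gives
\[
a\ll Z\ll ya^2/C.
\]
So $ya$ is large, and $a,b$ are the true sizes of $\alpha,\beta$. These inequalities give \eqref{local}. With \eqref{thin}, they also give $|\alpha+\beta|_v\ll Z/y+a^3/Z\ll a^2$.

\emph{Step 2. If $r$ has type $\tau$ and $r^{-1}h(\lambda,q)g_0\in\Omega_0$, then}
\begin{equation}\label{direction}
r^{-1}E_{31}r=\tfrac12Y^2\alpha^2\beta\Big(X_3+\sum_ix_iX_i\Big),\qquad|x_i|_v\ll\eta.
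\end{equation}

We have $h(\lambda,q)r_0=zr\omega$ with $\omega\in\Omega$ and $|z|\asymp1$. The first rows give $(1,\alpha,\zeta)=(z\lambda)^{-1}(1,\alpha_0,0)\omega^{-1}$. Hence $|\zeta|_v\ll\max(1,a)/y$ by \eqref{entries}. By \eqref{X}, the coordinates of $2r^{-1}E_{31}r$ in the basis $X_1,\dots,X_8$ are
\begin{gather*}
-2Y\zeta\zeta^*,\quad Y(\beta\zeta-\alpha\zeta^*),\quad Y^2\alpha^2\beta-Y^2(\alpha+\beta)\zeta,\quad-3Y\alpha\beta,\\
-\zeta-\zeta^*,\quad\alpha-\beta,\quad-Y(\alpha+\beta),\quad2/Y.
\end{gather*}
By Step 1, every term other than $Y^2\alpha^2\beta$ has module $\ll ya^2\max(1,b)=\eta\,\Xi$. This proves \eqref{direction}.

\emph{Step 3.} Recall that $f_v=\mathsf L_{X_3}f_v^\flat$. On $f_v^\flat(r^{-1}h(\lambda,q)g_0)$, the derivative $\partial_q$ acts as $\mathsf L_X$ with $X=\lambda^2r^{-1}E_{31}r$. So \eqref{direction} gives, at this point,
\[
f_v=\partial_q\Big(\frac{2f_v^\flat}{\lambda^2Y^2\alpha^2\beta}\Big)-\sum_ix_i\mathsf L_{X_i}f_v^\flat.
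\]
Let $S'$ be a set of bad places. Insert this identity at each $v\in S'$ into the integral defining $\phi$, and take Fourier transforms. Note that $|x|^2\ll|x|_v$ for bounded $x$. If $|\xi|_v\le\Xi_v$ for all $v\in S'$, we obtain
\[
|\hat\phi(\lambda,\xi)|^2\ll\prod_{v\in S'}\Big(\frac{|\xi|_v}{\Xi_v}+\eta_v\Big)\sum_j|\hat\phi_j(\lambda,\xi)|^2,
\]
for $O(1)$ functions $\phi_j$. These satisfy $\phi_j\ll\phi^*$, by Lemma \ref{reproduce}(2).

For given $\xi$, take $S'$ to be the set of bad places with $|\xi|_v\le\Xi_v$. At these places, \eqref{local} gives
\[
\varrho_v(\xi)\Big(\frac{|\xi|_v}{\Xi_v}+\eta_v\Big)\le\frac1{\Xi_v}+\eta_v\sigma_v\ll\frac1{\mathsf v_v}.
\]
At the other bad places, $\varrho_v(\xi)\le1/\Xi_v\ll1/\mathsf v_v$. Plancherel's theorem finishes the proof.
\end{proof}

This proves Proposition \ref{Pnorm}, and with it Proposition \ref{FJ}, Theorem \ref{second}, and Theorem \ref{main}.

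\end{document}
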